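\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\theoremstyle{remark}
\newtheorem{defn}[lemma]{Definition}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\inj}{\mathrm{inj}}
\newcommand{\el}{\mathrm{el}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\Qs}{\mathsf{Q}^{\parallel}}
\newcommand{\Ro}{\mathsf{R}^{\rightarrow}}

\title{Subexponential classical simulation of quantum\\ simultaneous messages for Boolean functions}
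\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider protocols in which two players, who share no entanglement, each send one quantum message to a referee. Klartag and Regev asked whether their exponential separation between quantum and classical communication for a Boolean function, $O(\log N)$ qubits against $N^{\Omega(1)}$ bits, can be achieved with simultaneous messages. We show that without entanglement it cannot. If a partial Boolean function has such a protocol with $Q$ qubits, then it has a classical randomized protocol with $2^{o(Q)}$ bits, sent in a single message from one player to the other. The previous general bound was $2^{O(Q)}$, and the statement is false for relations and for quantum one-way protocols. The proof starts from a dimension-free bound on the Kullback--Leibler divergence per copy between correlated and independent messages. We deduce that, given a short classical label, the acceptance probability is close to a polynomial in inner products between vectors known to the players. Our bound has no explicit rate, and it does not exclude a gap between $(\log N)^{O(1)}$ qubits and $N^{\Omega(1)}$ bits.
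\end{abstract}

\noindent\textit{MSC subject classifications.} Primary 68Q11, 81P68; secondary 94A17.

\noindent\textit{Keywords.} Communication complexity; quantum simultaneous messages; classical simulation; Kullback--Leibler divergence; regularity lemma.

\tableofcontents

\section{Introduction}

This paper deals with the classical cost of estimating
\begin{equation}\label{eq:p}
p_M(\psi,\phi)=\ip{\psi\otimes\phi}{M(\psi\otimes\phi)}
\end{equation}
when the dimension $d$ is large. Here $M$ is a known operator of norm at most $1$ on $\CC^d\otimes\CC^d$, Alice knows the unit vector $\psi\in\CC^d$, and Bob knows the unit vector $\phi\in\CC^d$. If $0\le M\le I$, then~\eqref{eq:p} is the acceptance probability of a quantum simultaneous message passing (SMP) protocol: each player sends $\lceil\log_2 d\rceil$ qubits to a referee, who measures the two messages jointly and outputs one bit.

Quantum SMP is the weakest of the standard models of quantum communication. In the next stronger model, one-way communication, Klartag and Regev~\cite{KR} proved that a partial Boolean function on $N$ bits can have a protocol with $O(\log N)$ qubits and yet require $N^{\Omega(1)}$ classical bits, with any amount of interaction. They asked whether this can be strengthened to SMP, and remarked that for functions it was unclear whether such a separation can exist. Separations from interactive classical communication have since been found when the players share entanglement~\cite{Gav16,GRT}, and when the problem is a relation~\cite{Gav19}. The case of a function and unentangled players has remained open.

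We prove that~\eqref{eq:p} can be estimated to any fixed accuracy from a single classical message of $d^{o(1)}$ bits, whatever the operator $M$. Consequently, every Boolean function with a quantum SMP protocol of $O(\log N)$ qubits has a classical one-way protocol of $N^{o(1)}$ bits. For unentangled players and a gap of the size obtained in~\cite{KR}, the answer to the question is therefore negative.

The reason is that the referee can do little more than compare parts of the two messages. The basic example is the swap test~\cite{BCWW}. Its acceptance probability is a function of $\ip{\psi}{\phi}$, which Bob can estimate from a short random sketch of $\psi$. We show that, once $\psi$ and $\phi$ have been broken into suitable tensor factors, every $M$ acts approximately as a short sum of permutations of these factors, composed with linear maps on the individual factors.

Section~\ref{sec:main} states Theorems~\ref{thm:est} and~\ref{thm:sim}, reviews earlier work and outlines the argument. Section~\ref{sec:prelim} develops the information-theoretic tools. The two theorems are then proved in Sections~\ref{sec:est} and~\ref{sec:sim}.

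\section{Main results}\label{sec:main}

\subsection{Minimal notation}

Hilbert spaces are complex and finite-dimensional. We write $\norm{\cdot}$ for the norm of a vector and for the operator norm, and $T^*$ for the adjoint of $T$. A \emph{contraction} is a linear map of norm at most $1$, and a \emph{test} is an operator $T$ with $0\le T\le I$.

Let $f$ be a Boolean function defined on a subset of a product of two finite sets. We denote by $\Qs(f)$ the least total number of qubits in a quantum SMP protocol for $f$. The players and the referee may share random bits, but no entanglement. We denote by $\Ro(f)$ the least number of bits in a classical public-coin protocol in which Alice sends one message and Bob answers. In both cases the error probability is at most $1/3$ on every input in the domain of $f$, and local computation is free.

\subsection{Estimation of a joint measurement on a product state}

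\begin{thm}\label{thm:est}
For all $\varepsilon,\gamma\in(0,1)$ there is a constant $C$ with the following property. For every $d\ge1$ and every contraction $M$ on $\CC^d\otimes\CC^d$, there is a classical public-coin protocol such that, for all unit vectors $\psi,\phi\in\CC^d$:
\begin{itemize}
\item Alice, who knows $\psi$, sends one message of at most $Cd^\varepsilon$ bits;
\item Bob, who knows $\phi$, outputs a number that is within $\gamma$ of $p_M(\psi,\phi)$ with probability at least $1-\gamma$.
\end{itemize}
\end{thm}

\subsection{Simulation of quantum simultaneous messages}

\begin{thm}\label{thm:sim}
For every $\varepsilon>0$ there is a constant $C_\varepsilon$ such that every partial Boolean function $f$ satisfies
\[ \Ro(f)\le C_\varepsilon\, 2^{\varepsilon\,\Qs(f)}. \]
In particular, if $\Qs(f_N)=O(\log N)$, then $\Ro(f_N)\le N^{o(1)}$.
\end{thm}

The bound does not involve the length of the inputs. By symmetry, it also holds when the message goes from Bob to Alice.

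\medskip
\noindent\textit{Discussion on the assumptions.} Both the simultaneity of the messages and the Boolean output are needed. With $O(\log N)$ qubits, a one-way protocol can compute a function~\cite{KR}, and an unentangled SMP protocol can solve a relation~\cite{Gav19}, that requires $N^{\Omega(1)}$ bits of interactive classical communication.

\medskip
\noindent\textit{Discussion on the rate.} The proof passes to subsequences and gives no explicit value for $C_\varepsilon$. Much of the literature calls a protocol efficient when its cost is polylogarithmic. With that convention, one can still ask for a function with $\Qs(f_N)=(\log N)^{O(1)}$ and polynomial classical complexity. We do not settle this version of the question. We show that such a function must have $\Qs(f_N)/\log N\to\infty$. Some overhead is unavoidable in Theorem~\ref{thm:sim}, since there are total functions with $\Ro(f)=\Omega(\Qs(f)^2)$~\cite{Gav26b}.

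\subsection{Literature overview}

\subsubsection{Separations}

Raz~\cite{Raz} gave the first exponential separation between bounded-error quantum and classical communication for a partial function. Klartag and Regev~\cite{KR} obtained one with a single quantum message, and Gavinsky~\cite{Gav26a} recently separated two-message quantum protocols from classical ones by a total function.

In the SMP model, quantum fingerprints~\cite{BCWW} give an exponential saving over classical SMP without public coins. Gavinsky~\cite{Gav17} found a partial function that costs $O(\log^2N)$ qubits and remains hard for classical SMP with public coins. Against interactive classical protocols, the functional separations of Gavinsky~\cite{Gav16} and of Girish, Raz and Tal~\cite{GRT} use shared entanglement. The unentangled separation of~\cite{Gav19}, $O(\log N)$ qubits against $\Omega(N^{1/3})$ bits, is for a relation.

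\subsubsection{Simulations}

Kremer~\cite{Kre} showed that $Q$ qubits can be simulated with $2^{O(Q)}$ bits. For a pure message in dimension $d$, Raz's protocol~\cite{Raz} solves the associated decision problem with $O(\sqrt d)$ bits. These protocols do not use the fact that Bob's message is also short, and by~\cite{KR} no simulation that ignores this fact can cost $d^{o(1)}$ bits.

Better bounds are known in two special cases. If Bob's message consists of $c$ classical bits, then Gavinsky, Regev and de Wolf~\cite{GRW}, building on Aaronson~\cite{Aar}, replace Alice's $Q$ qubits by $O(Qc)$ bits. If the referee only repeats swap tests~\cite{GKW}, then it suffices to estimate an inner product~\cite{AMS,KNR}. We are not aware of an earlier subexponential simulation for two quantum messages and a general measurement. Our proof reduces the general case to a combination of these two special cases.

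\subsection{Proof overview}

By the minimax principle we may take $(\psi,\phi)$ random, with a known but arbitrary joint law. Section~\ref{sec:prelim} compares correlated random vectors with independent ones. A telescoping sum of entropies yields a number $m$ of copies for which the Kullback--Leibler divergence between the two situations is $O(m)$, with no factor $\log d$. After conditioning on a short label, a test that independent vectors rarely pass is then rarely passed by the correlated vectors too (Proposition~\ref{prop:change}). Applied to a projection on symmetric tensors, this transfers bounds on the injective norm (Proposition~\ref{prop:inj}).

Section~\ref{sec:est} has four steps. We first write $\psi$ and $\phi$ approximately as polynomials in \emph{primitive} vectors, which do not correlate with images of tensor products of vectors of smaller dimension. We then show that an operator has negligible matrix elements between products of primitive vectors, unless it correlates with a permutation of the factors composed with local maps. We next approximate any contraction by a short sum of such operators. Their matrix elements are products of inner products, which the protocol estimates in the last step.

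Several of the techniques have well-known antecedents. The conditioning is a variant of correlation rounding~\cite{BRS,BH}, and the choice of $m$ resembles the entropy decrement argument~\cite{Tao}. The symmetric projection is a many-copy form of the product test~\cite{HM}. The decomposition is an energy increment argument as in~\cite{FK,LS}, close in spirit to the regularization of Gaussian polynomials in~\cite{DS}. The bounded approximation in the third step adapts the boosting argument of~\cite{TTV} to operators.

\section{Preliminary results}\label{sec:prelim}

\subsection{Further notation}

In this section and the next, $\varepsilon\in(0,1)$ is fixed and $d\to\infty$ along a sequence of integers. All objects may depend on $d$, except those called \emph{fixed}, and statements are meant for $d$ large. We put
\[ q=\log d,\qquad n=\lceil d^\varepsilon\rceil, \]
with natural logarithms. For each $d$ the probability space is finite. A \emph{random vector} takes its values in the unit ball of a Hilbert space of dimension at most $d^C$, for a fixed $C$. A random variable has \emph{length} $\ell$ if it takes at most $e^\ell$ values. It is a \emph{label} if it has length $n^2q^C$ for a fixed $C$. A tuple consisting of a fixed number of labels is again a label.

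We write $\norm{\cdot}_1$ and $\norm{\cdot}_2$ for the trace and Hilbert--Schmidt norms. For $v\in\calH_1\otimes\dots\otimes\calH_l$, the $j$-th \emph{marginal} of $v$ is the partial trace of $vv^*$ onto $\calH_j$, and the \emph{injective norm} of $v$ is
\[ \norm{v}_\inj=\max\{|\ip{a_1\otimes\dots\otimes a_l}{v}|:\ \norm{a_1},\dots,\norm{a_l}\le1\}. \]

The letter $H$ denotes the von Neumann or Shannon entropy, and $D(\rho\|\sigma)=\tr\rho(\log\rho-\log\sigma)$ is the Kullback--Leibler divergence between density matrices. We use the following standard facts, see~\cite{Wat}:
\begin{itemize}
\item $D$ does not increase under partial traces or measurements;
\item $D(\rho\|\sigma)\ge\frac12\norm{\rho-\sigma}_1^2$;
\item $H(\rho)-\sum_ip_iH(\rho_i)=\sum_ip_iD(\rho_i\|\rho)$ for a mixture $\rho=\sum_ip_i\rho_i$.
\end{itemize}
We also use the Donsker--Varadhan inequality for two probability laws $\mu,\mu'$:
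\begin{equation}\label{eq:DV}
\E_\mu(X)\le D(\mu\|\mu')+\log\E_{\mu'}(e^X).
\end{equation}

\subsection{Concentration after conditioning}

\begin{lemma}\label{lem:pin}
Let $\xi$ be a random variable in the unit ball of $\CC^{d'}$, where $d'$ is arbitrary. Let $\delta\in(0,1)$ and $\ell\ge1$. There is a function $t$ of $\xi$, of length $5q\ell\delta^{-2}\log(2d')$, with the following property. Except for one value of $t$, which has probability at most $1/q$, every deterministic contraction $T$ satisfies
\[ \P\big(|\ip{\xi}{T\xi}-\E(\ip{\xi}{T\xi}\mid t)|>2\delta\ \big|\ t\big)\le4e^{-\ell}. \]
\end{lemma}

\begin{proof}
By adding a coordinate, we may assume that $\xi$ is a unit vector in $\CC^{d'+1}$. Let $\lambda=\delta^2/(2\ell+2)$. Among all functions $t$ of $\xi$, choose one that minimizes
\[ \E H(\rho_t)+\lambda H(t),\qquad\text{where }\rho_t=\E(\xi\xi^*\mid t). \]
Comparison with a constant function gives $H(t)\le H_0:=4\ell\delta^{-2}\log(2d')$.

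Fix a value of $t$ and a Hermitian contraction $T$. Suppose that the event $\ip{\xi}{T\xi}>\tr(T\rho_t)+\delta$ has conditional probability $p\ge e^{-\ell}$. The mean of $\xi\xi^*$ on this event differs from $\rho_t$ by more than $\delta$ in trace norm. Split the value of $t$ according to this event. Relative to the probability of that value, the first term of the objective decreases by more than $p\delta^2/2$. The second increases by at most $\lambda p(1+\log(1/p))\le p\delta^2/2$. This contradicts minimality, so $p<e^{-\ell}$. Applying this to the real and imaginary parts of a contraction, with both signs, gives the stated bound.

By Markov's inequality, the values of $t$ of probability less than $e^{-qH_0}$ have total probability at most $1/q$. We merge them into the exceptional value, which leaves at most $e^{qH_0}+1$ values.
\end{proof}

To apply the lemma \emph{given} a random variable $\omega$ means to apply it to each conditional law of $\xi$. Then $t$ is a function of $(\omega,\xi)$, of the same length.

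\begin{defn}[Pinned vector]\label{def:pin}
Let $s$ be a random variable and $\rho\ge0$ an $s$-measurable matrix of trace at most $1$. A random vector $z$ is \emph{pinned at $\rho$ by $s$} if
\[ \sup\ \E\max_{T\in\calT_s}|\ip{z}{Tz}-\tr(T\rho)|\to0, \]
where the supremum is over all ways of assigning to each value of $s$ a set $\calT_s$ of at most $\exp(n^2q^2)$ contractions.
\end{defn}

\subsection{A change of measure from the Kullback--Leibler divergence}

\begin{prop}\label{prop:change}
Let $k\ge1$ be fixed, let $z_1,\dots,z_k$ be random vectors of norm $1$, and let $\omega$ be any random variable. There are a fixed $K$ and a function $t$ of $(\omega,z_1,\dots,z_k)$, of length $n^2$, with the following property.

Let $u_1,\dots,u_k$ be independent given $(\omega,t)$, with $u_i$ having the conditional law of $z_i$. Put $z=\bigotimes_iz_i$ and $u=\bigotimes_iu_i$. Then for all fixed $j\ge1$ and $\theta\in(0,1)$, and all $(\omega,t)$-measurable tests $T$,
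\begin{equation}\label{eq:change}
\limsup\E\ip{u^{\otimes j}}{Tu^{\otimes j}}\le\theta^2
\ \Longrightarrow\
\limsup\E\ip{z^{\otimes j}}{Tz^{\otimes j}}\le\theta+\frac{Kj}{\log(1/\theta)}.
\end{equation}
\end{prop}

\begin{proof}
We may assume $k\ge2$, by adding a constant vector. Apply Lemma~\ref{lem:pin} given $\omega$ to $\xi=z^{\otimes\lceil q\rceil}$, with $\delta=1/q$ and $\ell=nq$. The resulting $t$ has length $O(nq^6)\le n^2$. Until the last paragraph, we condition on a value of $(\omega,t)$ with $t$ not exceptional.

\medskip
\noindent\textit{Bound on the divergence.} Let $\rho_m=\E(zz^*)^{\otimes m}$ and $h_m=H(\rho_m)/m$, so that $0\le h_m=O(q)$. The sum of $h_m-h_{km}$ over the powers $m$ of $k$ in $[\sqrt n,n]$ telescopes, and there are $\Omega(q)$ such powers. One of them therefore satisfies
\[ D(\rho_{km}\|\rho_m^{\otimes k})=km(h_m-h_{km})\le K_0m, \]
where $K_0$ is fixed and does not depend on $(\omega,t)$. View the $km$ copies as $k$ groups of $m$, and keep only the factors $z_i$ in the $i$-th group. Up to the order of the factors, this partial trace maps $\rho_{km}$ to $\E(zz^*)^{\otimes m}$ and $\rho_m^{\otimes k}$ to $\E(uu^*)^{\otimes m}$. Hence
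\begin{equation}\label{eq:KL}
D\big(\E(zz^*)^{\otimes m}\,\big\|\,\E(uu^*)^{\otimes m}\big)\le K_0m.
\end{equation}

\noindent\textit{Concentration under independence.} Let $F=\ip{u^{\otimes j}}{Tu^{\otimes j}}$ and $p_0=\E F$. Given $u_1,\dots,u_{i-1}$, the variable $\E(F\mid u_1,\dots,u_i)$ has the form $\ip{u_i^{\otimes j}}{T'u_i^{\otimes j}}$ for a test $T'$. Since $j\le q$, Lemma~\ref{lem:pin} applies to $T'$ tensored with the identity. Summing the $k$ martingale increments gives
\[ \P(F>p_0+2k/q)\le4ke^{-nq}. \]

\noindent\textit{Change of measure.} Let $p_1=\E\ip{z^{\otimes j}}{Tz^{\otimes j}}$ and $\lambda=-\log(p_0+2k/q)$, and suppose that $\lambda>0$. Perform the measurement $(T,I-T)$ on $r=\lfloor m/j\rfloor$ disjoint blocks of $j$ copies, and let $X$ be the number of acceptances. Under the first state in~\eqref{eq:KL}, $X$ has mean $rp_1$. Under the second, since $e^\lambda\le q$,
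\[ \E e^{\lambda X}\le\E(1+e^\lambda F)^r\le2^r+4ke^{-nq}(1+q)^n\le2^{r+1}. \]
Thus~\eqref{eq:DV} and~\eqref{eq:KL} give $\lambda rp_1\le K_0m+(r+1)\log2$. As $m\le2jr$, we obtain $p_1\le Kj/\lambda$ with $K=2K_0+2$.

We now average over $(\omega,t)$. Under the assumption in~\eqref{eq:change}, the probability that $t$ is exceptional or that $p_0>\theta$ is at most $\theta+o(1)$. Outside this event, $p_1\le Kj/\log(1/\theta)+o(1)$.
\end{proof}

We call $(t,u_1,\dots,u_k)$ a \emph{decoupling} of $z_1,\dots,z_k$ given $\omega$. To decouple vectors of norm at most $1$, we first make them unit vectors by adding one coordinate to each, and we delete these coordinates afterwards. Extending tests by zero shows that~\eqref{eq:change} still holds for $j=1$. In particular, for $(\omega,t)$-measurable tests $T$,
\begin{equation}\label{eq:contig}
\E\ip{u}{Tu}\to0\ \Longrightarrow\ \E\ip{z}{Tz}\to0.
\end{equation}

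\subsection{Decoupling of the injective norm}

Let $\Pi_r$ be the orthogonal projector of $(\calH_1\otimes\dots\otimes\calH_l)^{\otimes r}$ onto $\mathrm{Sym}^r(\calH_1)\otimes\dots\otimes\mathrm{Sym}^r(\calH_l)$.

\begin{lemma}\label{lem:sym}
Fix $l,r\ge1$. For $v\in\calH_1\otimes\dots\otimes\calH_l$ with $\norm v\le1$, we have
\[ \norm{\Pi_rv^{\otimes r}}^2\le\frac{l^{2r}}{\lceil r/l\rceil!}+o(1)\qquad\text{as }\norm v_\inj\to0, \]
uniformly in the dimensions.
\end{lemma}

\begin{proof}
Let $\delta=\norm v_\inj^{1/l}$, which we may assume positive. Let $P_i$ be the spectral projector of the $i$-th marginal of $v$ for the eigenvalues at least $\delta$, so that $\rank P_i\le1/\delta$. Write $v=v_0+\dots+v_l$, where
\[ v_0=P_1\cdots P_lv,\qquad v_i=P_1\cdots P_{i-1}(I-P_i)v\quad(i\ge1). \]
Then $\norm{v_0}\le\delta^{-l/2}\norm v_\inj=o(1)$. For $i\ge1$, the $i$-th marginal $\alpha$ of $v_i$ has trace at most $1$ and norm at most $\delta$.

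Expand $v^{\otimes r}$. The terms that contain $v_0$ contribute $o(1)$. Each of the other $l^r$ terms contains some $v_i$ in at least $r'=\lceil r/l\rceil$ positions. The projector $\Pi_r$ is dominated by the one that symmetrizes $\calH_i$ over $r'$ of these positions. The squared norm of the projected term is therefore at most
\[ \frac1{r'!}\sum_{\pi\in S_{r'}}\ \prod_{c\text{ cycle of }\pi}\tr(\alpha^{|c|})\le\frac1{r'!}+\delta. \]
The triangle inequality finishes the proof.
\end{proof}

\begin{prop}\label{prop:inj}
Let $(t,u_1,\dots,u_k)$ be a decoupling of random vectors $z_1,\dots,z_k$ given $\omega$. Let $W$ be an $(\omega,t)$-measurable contraction into $\calH_1\otimes\dots\otimes\calH_l$, with $l\ge1$ fixed. If $\E\norm{Wu}_\inj\to0$, then $\E\norm{Wz}_\inj\to0$.
\end{prop}

\begin{proof}
Extending $W$ by zero to the added coordinates, we may assume that all vectors have norm $1$. Fix $\delta\in(0,1)$ and a large integer $j$. Let $r=\lceil\delta^2j/2\rceil$ and $\beta=\delta^{2j}2^{-j}/16$. For $J\subset\{1,\dots,j\}$ with $|J|=r$, let $G_J$ act as $(W^*)^{\otimes r}\Pi_rW^{\otimes r}$ on the copies in $J$ and as the identity on the others. Let $G=\sum_JG_J$, and let $T$ be the spectral projector of $G$ for the eigenvalues at least $\beta$. Since $T\le G/\beta$, Lemma~\ref{lem:sym} gives
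\[ \limsup\E\ip{u^{\otimes j}}{Tu^{\otimes j}}\le\theta_j^2:=\frac{2^jl^{2r}}{\beta\,\lceil r/l\rceil!}. \]
Because of the factorial, $\log(1/\theta_j)/j\to\infty$ as $j\to\infty$.

Suppose that $\norm{Wz}_\inj\ge\delta$. Choose a unit product vector $a$ with $|\ip a{Wz}|\ge\delta$, and let $w=W^*a/\norm{W^*a}$. Then $\delta\le\norm{W^*a}\le1$, and $z=\alpha w+w'$ with $w'\perp w$ and $|\alpha|\ge\delta$. Expand $z^{\otimes j}=\sum_Bv_B$, where $v_B$ has the factor $\alpha w$ at the positions in $B$ and $w'$ elsewhere. The $v_B$ are orthogonal, and their squared norms are binomial weights. For $j$ large in terms of $\delta$, the terms with $|B|<r$ thus have a sum of norm at most $1/4$.

If $|B|\ge r$, choose $J\subset B$ of size $r$. Then $v_B$ lies in the range of the projector $Q_J=(ww^*)^{\otimes J}\otimes I$. Since $\Pi_r\ge(aa^*)^{\otimes r}$, we have $Q_J\le\delta^{-2j}G$. It follows that
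\[ \norm{(I-T)Q_J}^2\le\delta^{-2j}\beta=2^{-j}/16. \]
As $\sum_B\norm{v_B}\le2^{j/2}$, we conclude that $\norm{(I-T)z^{\otimes j}}\le1/2$, that is, $\ip{z^{\otimes j}}{Tz^{\otimes j}}\ge3/4$. By~\eqref{eq:change},
\[ \frac34\limsup\P(\norm{Wz}_\inj\ge\delta)\le\theta_j+\frac{Kj}{\log(1/\theta_j)}. \]
The right-hand side tends to $0$ as $j\to\infty$, and $\delta$ is arbitrary.
\end{proof}

\section{Proof of Theorem~\ref{thm:est}}\label{sec:est}

\subsection{Decomposition into primitive vectors}

Let $d_h=n^{h+2}$ for $h\ge0$. For an integer $c\ge1$, a \emph{$c$-dictionary} at level $h$ is a nonempty family of at most $\exp(n^2q^c)$ contractions $P:(\CC^{d_h})^{\otimes c}\to\CC^{d_{h+1}}$. Its \emph{atoms} are the vectors $P(a_1\otimes\dots\otimes a_c)$, with $P$ in the family and all $\norm{a_i}\le1$. The set of atoms is closed under multiplication by scalars of modulus at most $1$. The atoms of two $c$-dictionaries are all atoms of a single $(c+1)$-dictionary, because an extra factor can be contracted with a constant unit vector.

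\begin{defn}[Primitive vector]
Let $h\ge0$ be fixed. A random vector $z$ in $\CC^{d_{h+1}}$ is \emph{primitive} if, for every fixed $c$,
\[ \sup\ \E\max_{a\text{ atom}}|\ip az|\to0, \]
where the supremum is over all deterministic $c$-dictionaries at level $h$.
\end{defn}

A \emph{polynomial} is a sum of a fixed number of terms $P(\zeta_1\otimes\dots\otimes\zeta_k)$. In each term $k\ge0$ is fixed, the $\zeta_i$ are primitive (possibly at different levels), and $P$ is a linear map that is determined by a label and whose norm is bounded by a fixed constant. For $k=0$ the term is a bounded vector determined by a label.

\begin{prop}\label{prop:dec}
Fix $h\ge0$ and $\gamma>0$, and let $z$ be a random vector in $\CC^{d_h}$. Along a subsequence, there is a polynomial $\tilde z$, whose labels and primitive vectors are functions of $z$, such that $\P(\norm{z-\tilde z}>\gamma)\le\gamma$.
\end{prop}

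\begin{proof}
We argue by induction on $h$. For $h=0$, the nearest point to $z$ in a $\gamma$-net of the unit ball of $\CC^{n^2}$ is a label.

Now let $z$ take its values in $\CC^{d_{h+1}}$, and define
\[ e_c(d)=\inf_\calA\ \E\operatorname{dist}(z,c\conv\calA)^2, \]
where $\calA$ ranges over the sets of atoms of $c$-dictionaries at level $h$. These numbers lie in $[0,1]$ and are nonincreasing in $c$. Pass to a subsequence along which $e_c(d)\to e_c$ for every $c$, and let $e=\lim_ce_c$. Choose $c_d\to\infty$ so slowly that $e_{c_d}(d)$ and $e_{c_d+2}(d)$ both tend to $e$.

Fix $c$. Let $\calA$ and $\calA'$ attain $e_c(d)$ and $e_{c_d}(d)$ to within $1/d$. Let $v$ and $v'$ be the nearest points to $z$ in the compact convex sets
\[ c\conv\calA\ \subset\ (c_d+1)\conv(\calA\cup\calA'), \]
respectively, and put $\zeta=z-v'$. Then $\norm\zeta\le\norm z\le1$ and $\E\norm\zeta^2\to e$. By convexity, $\norm{v-v'}^2\le\norm{z-v}^2-\norm\zeta^2$, so
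\begin{equation}\label{eq:close}
\limsup\E\norm{v-v'}^2\le e_c-e.
\end{equation}

We claim that $\zeta$ is primitive. Take any $c'$-dictionary with $c'$ fixed, and let $a$ be an atom that maximizes $|\ip a\zeta|$. The vector $v'+\ip a\zeta a$ lies in $(c_d+2)\conv\calA''$, where $\calA''$ is the set of atoms of a deterministic $(c_d+2)$-dictionary. Its squared distance to $z$ is at most $\norm\zeta^2-|\ip a\zeta|^2$. Hence $\E|\ip a\zeta|^2\le\E\norm\zeta^2-e_{c_d+2}(d)\to0$, which proves the claim.

We have $z=\zeta+v+(v'-v)$, and~\eqref{eq:close} makes the last term as small as we wish by taking $c$ large. For any $r$, the vector $v$ is within $c/\sqrt r$ of a vector of the form
\[ \frac cr\sum_{i=1}^rP_i(a_{i,1}\otimes\dots\otimes a_{i,c}), \]
as one sees by sampling $r$ atoms from a convex combination that represents $v/c$ (Maurey's argument). Fix $r$ large, and choose such a vector as a function of $z$. The tuple $(P_1,\dots,P_r)$ is a label, and the $a_{i,j}$ are a fixed number of random vectors in $\CC^{d_h}$. By induction, along a further subsequence, each of them can be approximated in probability by a polynomial, to any fixed accuracy. Substituting these polynomials and expanding gives $\tilde z$.
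\end{proof}

\subsection{Matrix elements between primitive vectors}

In this subsection and the next, we work under the following assumptions:
\begin{itemize}
\item $k,l\ge0$ are fixed and $s$ is a label;
\item $z_i\in Z_i$ for $1\le i\le k$, and $z'_j\in Z'_j$ for $1\le j\le l$, are primitive vectors;
\item $z_i$ is pinned at $\rho_i$ by $s$, and $z'_j$ is pinned at $\rho'_j$ by $s$.
\end{itemize}
The joint law is arbitrary, and the same vector may appear several times. Put $z=\bigotimes_iz_i$, $z'=\bigotimes_jz'_j$ and $\sigma=\bigotimes_i\rho_i$.

If $k=l\ge1$, a map $\bigotimes_iZ_i\to\bigotimes_jZ'_j$ is \emph{elementary} if it is a tensor product of contractions $L_i:Z_i\to Z'_{\pi(i)}$, for some permutation $\pi$. For such a map $E$ we have
\begin{equation}\label{eq:prod}
\ip{z'}{Ez}=\prod_{i=1}^k\ip{z'_{\pi(i)}}{L_iz_i}.
\end{equation}
If $k=l=0$, the elementary maps are the scalars of modulus at most $1$. If $k\ne l$, only the zero map is elementary. Define
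\[ \norm W_\el=\max\{|\tr(\sigma E^*W)|:\ E\text{ elementary}\}. \]

\begin{prop}\label{prop:count}
Assume that $k\le l$, and let $W:\bigotimes_iZ_i\to\bigotimes_jZ'_j$ be an $s$-measurable contraction. If $\E\norm W_\el\to0$, then $\E|\ip{z'}{Wz}|\to0$.
\end{prop}

\begin{proof}
The case $l=0$ is trivial, so let $l\ge1$. Let $Q_j$ be the spectral projector, for the eigenvalues at least $1/n$, of the partial trace of $W\sigma W^*$ onto $Z'_j$. It is $s$-measurable and has rank at most $n$. The unit balls of its possible ranges therefore consist of atoms of one $c$-dictionary, with $c$ fixed. Since $z'_j$ is primitive, $\E\norm{Q_jz'_j}\to0$. Put $V=\big(\bigotimes_j(I-Q_j)\big)W$. Then
\[ \norm V_\el\le\norm W_\el\qquad\text{and}\qquad|\ip{z'}{Wz}|\le\norm{Vz}_\inj+\sum_j\norm{Q_jz'_j}. \]
Let $(t,u_1,\dots,u_k)$ be a decoupling of $z_1,\dots,z_k$ given $s$ (for $k=0$, take $u=z=1$). By Proposition~\ref{prop:inj}, it suffices to prove that $\E\norm{Vu}_\inj\to0$.

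We realize $u_i$ as a function of $(s,t,Y_i)$, where $Y_1,\dots,Y_k$ and $(s,t)$ are mutually independent. Let $r_i\in Z_i\otimes\bar Z_i$ be the vector corresponding to the operator $\rho_i^{1/2}$. Its marginal on $Z_i$ is $\rho_i$. For $0\le i\le k$, define
\[ v_i=(V\otimes I)(r_1\otimes\dots\otimes r_i\otimes u_{i+1}\otimes\dots\otimes u_k). \]
A map $g:\{1,\dots,i\}\to\{1,\dots,l\}$ lets us view $v_i$ as a tensor with $l$ factors
\[ \calH_j=Z'_j\otimes\bigotimes_{a:\,g(a)=j}\bar Z_a. \]
Let $\norm{v_i}_g$ be the corresponding injective norm. We prove by downward induction on $i$ that
\begin{equation}\label{eq:ind}
\E\norm{v_i}_g\to0\quad\text{for every }g.
\end{equation}
The case $i=0$ is the statement we need.

\medskip
\noindent\textit{Initialization.} Let $i=k$. If $g$ misses an index $j$, then the marginal of $v_k$ on $\calH_j=Z'_j$ has norm at most $1/n$, so $\norm{v_k}_g\le n^{-1/2}$. Otherwise $k=l$ and $g$ is a permutation. In that case
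\[ \norm{v_k}_g=\max\big|\tr\big((A_1\otimes\dots\otimes A_k)^*V\sigma^{1/2}\big)\big|, \]
where the maximum is over maps $A_a:Z_a\to Z'_{g(a)}$ with $\norm{A_a}_2\le1$. As a function of a single $A_a$, the trace equals $\tr(A_a^*L\rho_a^{1/2})$. Here $L$ is a contraction, because it is obtained by contracting $V\otimes I$ with vectors of norm at most $1$. If the trace has modulus $\eta$, then $\norm{L\rho_a^{1/2}}_2\ge\eta$. Replacing $A_a$ by $L\rho_a^{1/2}$, which is admissible, thus gives a trace of at least $\eta^2$. After doing this for $a=1,\dots,k$, the trace has the form $\tr(\sigma E^*V)$ with $E$ elementary. Hence $\norm{v_k}_g^{2^k}\le\norm V_\el$, and~\eqref{eq:ind} follows.

\medskip
\noindent\textit{Induction.} Assume~\eqref{eq:ind} for some $i\ge1$, and let $g$ be defined on $\{1,\dots,i-1\}$. Put $Y=(Y_{i+1},\dots,Y_k)$ and $\omega=(s,t,Y)$. The pair $(s,u_i)$ is independent of $Y$ and has the same law as $(s,z_i)$. Write $Z_i=\CC^{d_{h+1}}$ and $v_{i-1}=Fu_i$, where $F:Z_i\to\bigotimes_j\calH_j$ is an $\omega$-measurable contraction. Choose unit vectors $a_j\in\calH_j$, as functions of $(\omega,u_i)$, such that $a=\bigotimes_ja_j$ satisfies
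\[ \norm{v_{i-1}}_g=|\ip a{Fu_i}|. \]
Decouple $a_1,\dots,a_l$ given $\omega$. Call $t'$ the resulting variable of length $n^2$, and let $\alpha_j=\E(a_ja_j^*\mid\omega,t')$. Let $P_j^0$, $P_j^1$ and $P_j^2$ be the spectral projectors of $\alpha_j$ for the intervals
\[ [1/d_0,1],\qquad[1/d_h,1/d_0),\qquad[0,1/d_h). \]
It suffices to show that $\E|\ip{Pa}{Fu_i}|\to0$ for each of the $3^l$ projectors $P=\bigotimes_jP_j^{b_j}$. There are three cases.

\medskip
\noindent\textit{Case 1: no $b_j$ equals $2$.} Each $P_j^{b_j}$ has rank at most $d_h$. For a given value of $Y$, the map $F$ and these projectors are determined by the label $(s,t,t')$. Thus $F^*Pa$ is an atom of a $c$-dictionary at level $h$ that depends only on $Y$, with $c$ fixed. The claim follows because $u_i$ is primitive and independent of $Y$.

\medskip
\noindent\textit{Case 2: one $b_j$ equals $2$ and another is nonzero.} We have $|\ip{Pa}{Fu_i}|^2\le\ip a{Ta}$ for the test $T=PFF^*P$. The conditional mean of this test on the decoupled vectors is
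\[ \tr\Big(FF^*P\Big(\bigotimes_j\alpha_j\Big)P\Big)\le\frac{\tr(FF^*)}{d_hd_0}\le\frac{d_{h+1}}{d_hd_0}=\frac1n. \]
The claim follows from~\eqref{eq:contig}.

\medskip
\noindent\textit{Case 3: $b_j=2$ for one index $j$, and $b_{j'}=0$ for all $j'\ne j$.} For $j'\ne j$, round $P_{j'}^0a_{j'}$ to a $(1/d)$-net of the unit ball of the range of $P_{j'}^0$. This range has dimension at most $n^2$. The tensor product $w$ of the rounded vectors therefore belongs to a set of size $\exp(O(n^2q))$ that is determined by $(\omega,t')$. Let $F_w=(w^*\otimes I)F$, a contraction from $Z_i$ to $\calH_j$. Then
\[ |\ip{Pa}{Fu_i}|\le\norm{F_wu_i}+l/d. \]
For given $s$ and $Y$, the operator $F_w^*F_w$ takes at most $\exp(O(n^2q))$ values as $t$, $t'$ and $w$ vary. Since $z_i$ is pinned at $\rho_i$ by $s$,
\[ \E\norm{F_wu_i}^2=\E\tr(F_w^*F_w\rho_i)+o(1)=\E\norm{(w^*\otimes I)v_i}^2+o(1). \]
The last norm is at most $\norm{v_i}_{g'}$, where $g'$ extends $g$ by $g'(i)=j$. The claim follows from the induction hypothesis.
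\end{proof}

\subsection{Approximation by elementary operators}

To apply Proposition~\ref{prop:count} to a general $W$, we must remove its correlation with elementary maps while keeping the operator norm bounded.

\begin{prop}\label{prop:approx}
Let $W:\bigotimes_iZ_i\to\bigotimes_jZ'_j$ be an $s$-measurable contraction, and fix $\gamma>0$. There is an $s$-measurable sum $S$ of at most $n$ elementary maps such that
\[ \limsup\E|\ip{z'}{(W-S)z}|\le\gamma. \]
\end{prop}

\begin{proof}
If $k\ne l$, take $S=0$ and apply Proposition~\ref{prop:count} to $W$ or to $W^*$. If $k=l=0$, take $S=W$. From now on, $k=l\ge1$.

\medskip
\noindent\textit{Step 1: domination by a product.} Let $\Gamma=\E(zz^*\mid s)$. For a fixed $\Lambda>1$, let $\Delta$ be the positive part of $\Gamma-\Lambda\sigma$, and let $T$ be the projector onto its range. Then $\tr(T\sigma)\le1/\Lambda$ and $\tr\Delta\le\tr(T\Gamma)\le1$. Take a decoupling $(t,u_1,\dots,u_k)$ given $s$. Definition~\ref{def:pin}, applied with one contraction for each value of $t$, gives
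\[ \E\norm{\E(z_iz_i^*\mid s,t)-\rho_i}_1\to0. \]
Hence $\limsup\E\ip u{Tu}\le1/\Lambda$. By~\eqref{eq:change}, $\limsup\E\tr\Delta$ tends to $0$ as $\Lambda\to\infty$. Define $\Gamma'$ and $\Delta'$ from $z'$ in the same way, and fix $\Lambda$ so large that
\begin{equation}\label{eq:Delta}
\limsup\E\big(2\sqrt{\tr\Delta}+4\sqrt{\tr\Delta'}\big)\le\gamma/2.
\end{equation}

\noindent\textit{Step 2: reduction to a block-diagonal map.} Let $\tau_i$ be obtained from $\rho_i$ by replacing each eigenvalue $x$ with the least power of $2$ that is at least $\max(x,1/\dim Z_i)$. Then $\tau_i\ge\rho_i$, $\tr\tau_i\le4$, and $\tau_i$ has $O(q)$ distinct eigenvalues. Write the spectral decomposition of $\tau=\bigotimes_i\tau_i$ as $\sum_a2^{-a}P_a$, and let $p_a=2^{-a}\rank P_a$, so that $\sum_ap_a\le4^k$. Define $\tau'_j$, $\tau'$, $P'_b$ and $p'_b$ likewise.

Partition $\mathbb Z$ into intervals of a fixed length $w$, and write $a\not\sim b$ when $a$ and $b$ lie in different intervals. Among the $w$ possible partitions, at most $|a-b|$ separate $a$ from $b$. We can therefore choose the partition, as a function of $s$, so that
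\begin{equation}\label{eq:cut}
\sum_{a\not\sim b}2^{-|a-b|/2}(p_a+p'_b)\le\frac{2\cdot4^k}w\sum_{x\in\mathbb Z}|x|2^{-|x|/2}\le\frac\gamma{2\Lambda},
\end{equation}
provided $w$ is large enough. For an interval $J$ of the partition, let $P_J=\sum_{a\in J}P_a$ and $P'_J=\sum_{b\in J}P'_b$. The map $W^\circ=\sum_JP'_JWP_J$ is a contraction.

There is a random phase $\beta$ such that
\[ \E\big(|\ip{z'}{(W-W^\circ)z}|\ \big|\ s\big)=\tr\big((W-W^\circ)X\big),\qquad X=\E(\beta zz'^*\mid s). \]
By the Cauchy--Schwarz inequality, $X=\Gamma^{1/2}G\Gamma'^{1/2}$ for a contraction $G$. Since $\Gamma\le\Lambda\tau+\Delta$, the map $U=(\Lambda\tau+\Delta)^{-1}\Gamma^{1/2}$ is such that $(\Lambda\tau)^{1/2}U$ and $\Delta^{1/2}U$ are contractions. Moreover,
\[ \Gamma^{1/2}=(\Lambda\tau)^{1/2}\big((\Lambda\tau)^{1/2}U\big)+\Delta^{1/2}\big(\Delta^{1/2}U\big). \]
The second term has Hilbert--Schmidt norm at most $\sqrt{\tr\Delta}\le1$, so the first has Hilbert--Schmidt norm at most $2$. Using the adjoint decomposition of $\Gamma'^{1/2}$, we obtain a contraction $G'$ with
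\[ \norm{X-\Lambda\tau^{1/2}G'\tau'^{1/2}}_1\le\sqrt{\tr\Delta}+2\sqrt{\tr\Delta'}. \]
Furthermore,
\[ \big|\tr\big((W-W^\circ)\tau^{1/2}G'\tau'^{1/2}\big)\big|\le\sum_{a\not\sim b}2^{-(a+b)/2}\min(\rank P_a,\rank P'_b), \]
which is at most the left-hand side of~\eqref{eq:cut}. Together with~\eqref{eq:Delta} and $\norm{W-W^\circ}\le2$, this gives
\begin{equation}\label{eq:block}
\limsup\E|\ip{z'}{(W-W^\circ)z}|\le\gamma.
\end{equation}

\noindent\textit{Step 3: bounded approximation.} Let $\calB$ be the space of maps $B$ with $B=\sum_JP'_JBP_J$. Let $\nu=\sum_J2^{-\min J}P_J$. The matrices $\sigma\le\tau\le\nu$ commute, and $\tr\nu\le C_0:=2^w4^k$. Equip $\calB$ with the inner product $\ip B{B'}_\nu=\tr(\nu B^*B')$. On each block, this is a multiple of the Hilbert--Schmidt inner product. The nearest contraction to $B\in\calB$ is therefore obtained by replacing each singular value $x$ of $B$ with $\min(x,1)$.

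For $E$ elementary, let $\hat E=\sum_JP'_JE\sigma\nu^{-1}P_J$. This is a contraction in $\calB$, and
\[ \tr(\sigma E^*B)=\ip{\hat E}B_\nu\qquad\text{for all }B\in\calB. \]
On a product of eigenspaces of the $\tau_i$, the map $\sigma\nu^{-1}$ equals $\bigotimes_i\rho_i\tau_i^{-1}$ times a scalar in $[0,1]$. Expanding over such products on both sides shows that $\hat E$ is a sum of $O(q^{2k})$ elementary maps.

Fix $\eta\in(0,1)$. Choose an odd real polynomial $\varphi$ such that, on $[0,2]$,
\[ |\varphi(x)|\le1\qquad\text{and}\qquad|\varphi(x)-\min(x,1)|\le\eta^2/(10C_0^2). \]
Define $\varphi(B)$ by replacing $x^{2i+1}$ with $B(B^*B)^i$; this applies $\varphi$ to the singular values of $B$. Start from $S=0$. As long as $\norm{W^\circ-S}_\el>\eta$, choose $E$ elementary with $\ip{\hat E}{W^\circ-S}_\nu>\eta$, and replace $S$ with
\[ \varphi\big(S+(\eta/C_0)\hat E\big). \]
Each $S$ is a contraction in $\calB$. Adding $(\eta/C_0)\hat E$ decreases $\norm{W^\circ-S}_\nu^2$ by at least $\eta^2/C_0$. Projecting onto the convex set of contractions, which contains $W^\circ$, does not increase this quantity. Using $\varphi$ in place of the projection adds at most $\eta^2/(2C_0)$. The procedure thus stops after at most $2C_0^2/\eta^2$ steps.

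If $E_1,E_2,E_3$ are elementary, then so is $E_1E_2^*E_3$. The final $S$ is therefore a sum of at most $q^{C(\eta)}$ elementary maps, with $C(\eta)$ independent of $d$ and $s$. Let $\eta$ tend to $0$ with $d$, so slowly that this number stays below $n$. Proposition~\ref{prop:count}, applied to $(W^\circ-S)/2$, gives $\E|\ip{z'}{(W^\circ-S)z}|\to0$. With~\eqref{eq:block}, this proves the proposition.
\end{proof}

\subsection{The protocol}

We now prove Theorem~\ref{thm:est}. For bounded $d$, Alice can send an approximation of $\psi$. Since $\varepsilon$ is arbitrary, it suffices to show that $n^8$ bits are enough for all large $d$.

Suppose that this fails for infinitely many $d$, with operators $M=M_d$. Rounding both inputs to a finite $(\gamma/8)$-net of the unit sphere changes $p_M$ by at most $\gamma/2$. By the minimax theorem, there is then a finitely supported law of $(\psi,\phi)$ under which no one-way protocol with $n^8$ bits achieves error $\gamma/2$ with probability $1-\gamma$. We construct such a protocol along a subsequence. Put $\gamma'=\gamma/40$.

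\medskip
\noindent\textit{Polynomial approximation.} Embed $\CC^d$ in $\CC^{d_h}$ for a fixed $h$, and extend $M$ by zero. Proposition~\ref{prop:dec} gives a polynomial $\tilde\psi$ that is a function of $\psi$, and a polynomial $\tilde\phi$ that is a function of $\phi$, each with accuracy $\gamma'$. With probability at least $1-2\gamma'$,
\begin{equation}\label{eq:poly}
|p_M(\psi,\phi)-p_M(\tilde\psi,\tilde\phi)|\le(1+\gamma')^4-1\le15\gamma'.
\end{equation}
Let $s_A$ and $s_B$ be the labels of the two polynomials. Let $\xi_A$ be the direct sum of the primitive vectors of $\tilde\psi$, divided by a fixed constant so that $\norm{\xi_A}\le1$. Define $\xi_B$ likewise. If $\zeta,\zeta'$ are primitive vectors of Alice and $L$ is a contraction, then $\ip{\zeta'}{L\zeta}$ is a fixed multiple of $\ip{\xi_A}{T\xi_A}$ for a contraction $T$. The same holds for Bob.

\medskip
\noindent\textit{Pinning.} Let $\ell_B=n^2q^C$, with $C$ fixed, exceed the length of $s_B$ by at least $n^2q^7$. We apply Lemma~\ref{lem:pin} twice with $\delta=1/q$:
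\begin{itemize}
\item to $\xi_A$ given $s_A$, with $\ell=2(\ell_B+n^2q^2)$, which gives a label $t_A$;
\item to $\xi_B$ given $(s_A,t_A,s_B)$, with $\ell=2n^2q^2$, which gives a label $t_B$ of length $n^2q^7$.
\end{itemize}
Alice sends $(s_A,t_A)$. Bob then knows the label $s=(s_A,t_A,s_B,t_B)$.

By a union bound, each primitive vector $\zeta$ of Bob is pinned at $\E(\zeta\zeta^*\mid s)$ by $s$. Each primitive vector $\zeta$ of Alice is pinned at $\E(\zeta\zeta^*\mid s_A,t_A)$ by $s$. Indeed, for given $(s_A,t_A)$, the union of the sets $\calT_s$ over the values of $(s_B,t_B)$ has at most $\exp(\ell_B+n^2q^2)$ elements, so a union bound applies again.

\medskip
\noindent\textit{Reduction to inner products.} Expanding the two polynomials writes $p_M(\tilde\psi,\tilde\phi)$ as a sum of a fixed number of terms $\ip{z'}{Wz}$. In each term, $z$ and $z'$ are tensor products of primitive vectors, and $W$ is $s$-measurable with bounded norm. Apply Proposition~\ref{prop:approx} to each term after rescaling. By~\eqref{eq:prod}, we obtain a quantity $\tilde p$ such that
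\begin{equation}\label{eq:tildep}
\limsup\E|p_M(\tilde\psi,\tilde\phi)-\tilde p|\le\gamma'^2,
\end{equation}
and $\tilde p$ is a linear combination, with bounded coefficients, of $O(n)$ products. Each product has a bounded number of factors $\ip{\zeta'}{L\zeta}$, where $\zeta,\zeta'$ are primitive vectors of the players and $L$ is a contraction determined by $s$. Bob knows all the maps $L$.

\medskip
\noindent\textit{Estimation of the factors.} There are three kinds of factors.
\begin{itemize}
\item \emph{Both vectors are Bob's.} He computes the factor exactly.
\item \emph{One vector is Alice's and the other is Bob's.} Up to conjugation, the factor is $\ip\zeta v$, where Alice knows $\zeta$, Bob knows $v$, and $\norm v\le1$. We use the standard random sketch~\cite{AMS}. Let $g_1,\dots,g_{n^4}$ be public vectors of independent uniform signs. For each of her primitive vectors $\zeta$, Alice sends the numbers $\ip\zeta{g_i}$, with $O(q)$ bits of precision each. Bob averages the products $\ip\zeta{g_i}\ip{g_i}v$. Given the inputs, these have mean $\ip\zeta v$ and second moment at most $3$. His mean error is $O(n^{-2})$.
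\item \emph{Both vectors are Alice's.} She also sends the variable $t''$ given by Lemma~\ref{lem:pin} for $\xi_A$, with $\delta=n^{-2}$ and $\ell=n^3$. It has length $O(n^7q^2)$. Bob uses the estimate $\tr(L\,\E(\zeta\zeta'^*\mid t''))$. At most $\exp(n^3/2)$ maps $L$ occur over all values of $s$. By a union bound, all these estimates have error $O(n^{-2})$ with probability $1-o(1)$.
\end{itemize}
Bob projects each estimate onto the unit disk and substitutes it in $\tilde p$. Since there are $O(n)$ products, the resulting error tends to $0$ in probability.

By~\eqref{eq:poly}, \eqref{eq:tildep} and Markov's inequality, Bob's total error is at most $17\gamma'<\gamma/2$ with probability at least $1-4\gamma'>1-\gamma$, for $d$ large. Alice sends $O(n^7q^2)\le n^8$ bits. This contradicts the choice of the law of $(\psi,\phi)$ and proves the theorem.\qed

\section{Proof of Theorem~\ref{thm:sim}}\label{sec:sim}

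We may assume that $\varepsilon<1$. Consider a quantum SMP protocol for $f$ with $Q=\Qs(f)$ qubits, and condition on its shared random bits. Since the players share no entanglement, the referee receives a product of two density matrices, one determined by each input. Each player can compute a purification of his or her own message, in dimension $d=4^Q$. The conditional acceptance probability is then $p_M(\psi,\phi)$, where $M$ is the referee's test tensored with the identity on the purifying systems.

The classical players draw the same shared random bits and run the protocol of Theorem~\ref{thm:est}, with exponent $\varepsilon/2$ and $\gamma=1/100$. Bob projects his estimate onto $[0,1]$ and accepts with that probability. On every input, the resulting acceptance probability is within $2\gamma$ of the quantum one. A majority vote over a fixed number of independent repetitions brings the error probability below $1/3$. Alice sends $O(d^{\varepsilon/2})=O(2^{\varepsilon Q})$ bits, where the implied constant depends only on $\varepsilon$.\qed

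\end{document}
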